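\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cl}{\overline}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Aw}{{\bf (A3)}$_{\bf w}$}
\newcommand{\FF}{\mathscr F}
\newcommand{\BB}{\mathscr B}
\renewcommand{\Re}{\operatorname{Re}}

\title{The exact threshold for partial regularity\\ of optimal maps between rough densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a general smooth cost, the optimal map between positive continuous densities is known to be a H\"older homeomorphism outside closed sets of measure zero. We determine exactly how much discontinuity of the densities this statement tolerates. Let $\rho$ be the product of the ratios $\sup/\inf$ of the two densities, which are only assumed measurable. If $\rho<17+12\sqrt2\approx33.97$, partial H\"older regularity holds for every twisted, nondegenerate $C^4$ cost and on every closed Riemannian manifold, with no curvature or convexity hypothesis. At $\rho=17+12\sqrt2$ it fails for every smooth cost violating the weak Ma--Trudinger--Wang condition: the generic optimal map is then discontinuous in every open set where the violation occurs. The threshold is the same in all dimensions $n\ge2$. The regularity theorem rests on a four-point maximum principle for the Monge--Amp\`ere equation, which gives the sharp, dimension-free rate at which sections of a solution can degenerate.
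\end{abstract}

\tableofcontents

\section{Introduction}

Let $f^+$ and $f^-$ be probability densities on $n$-dimensional domains $U$ and $V$, and let $c(x,y)$ be the cost of moving unit mass from $x$ to $y$. Monge's problem asks for a map $G$ attaining
\begin{equation}\label{monge}
\inf_{G_\#f^+=f^-}\int_U c(x,G(x))f^+(x)\,dx .
\end{equation}
We study the continuity of $G$ when $f^\pm$ are bounded away from zero and infinity but are otherwise merely measurable.

For the quadratic cost and a convex target, Caffarelli \cite{C90,C91,C92} proved that $G$ is locally H\"older continuous and injective. Figalli, Kim and McCann \cite{FKM} proved the same, on strongly $c$-convex domains, for costs satisfying the weak curvature condition \Aw\ of Ma, Trudinger and Wang \cite{MTW,TW}. The strict form of the condition had been treated by Loeper \cite{Loeper} and Liu \cite{Liu}, and closed manifolds are treated in the recent preprint \cite{OAI}. Loeper also showed that \Aw\ is necessary for continuity. The condition is very restrictive. It fails, for instance, on every Riemannian manifold with a negative sectional curvature.

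For a general cost one therefore looks for \emph{partial} regularity, that is, regularity outside closed sets of measure zero. De Philippis and Figalli \cite{DF} established this for general costs and \emph{continuous} densities. Sobolev estimates and variational proofs followed \cite{CF,GO,Goldman,OPR}. All these arguments compare $G$ with a map between constant densities, so they allow at most a small, unspecified oscillation of $f^\pm$. For the quadratic cost on nonconvex domains, in contrast, Figalli \cite{F10} and Figalli and Kim \cite{FK} need only upper and lower bounds on the densities; see \cite{CLLLW} for the dimension of the singular set when the data are smooth.

Here we show that partial regularity for general smooth costs persists far beyond the perturbative regime, and we find the exact point where it stops. The densities may jump by any combined factor smaller than
\[
\cot^4(\pi/8)=17+12\sqrt2 .
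\]
If this factor is allowed and \Aw\ fails, the singular set can be the whole domain. The constant depends neither on the dimension, nor on the cost, nor on how strongly \Aw\ is violated.

The origin of the threshold is as follows. In suitable coordinates a smooth cost differs from $-x\cdot y$ by $O(|x|^2|y|^2)$. Suppose the sections of height $h$ of the two Kantorovich potentials have diameters $d(h)$ and $d^*(h)$. The cost behaves like the bilinear one at this height as long as $(dd^*)^2\ll h$. So we need the sharp bound on $dd^*$ for solutions of $\lambda\le\det D^2u\le\Lambda$. We prove that, in every dimension,
\begin{equation}\label{rate}
d(h)\,d^*(h)\lesssim h^{2/p}\qquad\text{whenever}\qquad \Lambda/\lambda<\rho_p:=\cot^4\frac{\pi}{2p},
\end{equation}
and that $\rho_p$ cannot be increased. The threshold is $\rho_4$.

The proof has three new ingredients. The first is the maximum principle behind \eqref{rate} (Theorem~\ref{T:four}). It involves two values of a convex function, two values of its Legendre transform, and a variable coupling between them. Multiplying the variables is a familiar device from viscosity theory \cite{CIL}. The new point is that the resulting matrix inequality is preserved by the operator geometric mean \cite{Ando}, which allows it to be symmetrized and reduced to two dimensions without loss. The extremals are homogeneous solutions of the kind introduced by Wang \cite{Wang}, with a right-hand side constant on sectors, as in the linear examples of Piccinini and Spagnolo \cite{PS}. We pass from \eqref{rate} to partial regularity by an iteration modelled on that of \cite{DF}.

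The second ingredient is an explicit discontinuous optimal map, between almost constant densities, for the model cost $-x\cdot y+2x_1^2y_2^2$ (Proposition~\ref{P:torn}). The third is a multiscale modification of the source density, of contrast at most $\rho_4$, which makes this model appear as a blow-up of any cost violating \Aw\ (Proposition~\ref{P:cascade}). Loeper's counterexample \cite{Loeper} approximates a transport onto two atoms, so it gives no control of the density bounds. Our modification respects fixed bounds and fits inside an arbitrarily small ball, so it can be repeated everywhere.

\section{Main results}\label{S:main}

Let $n\ge2$. We work in either of two settings.

\medskip\noindent
{\bf (E)} $U,V\subset\R^n$ are bounded, open and connected, and $c$ is of class $C^\beta$ near $\cl U\times\cl V$ for some real $\beta>2$. On $\cl U\times\cl V$ we have $\det D^2_{xy}c\neq0$, and the maps $y\mapsto D_xc(x,y)$ and $x\mapsto D_yc(x,y)$ are injective.

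\smallskip\noindent
{\bf (R)} $U=V$ is a smooth closed connected Riemannian manifold and $c=\operatorname{dist}^2/2$. Densities refer to the Riemannian volume, and we set $\beta=\infty$.

\medskip
Densities are always bounded away from zero and infinity. The \emph{contrast} of a density is
\[
\omega(f):=\sup_x\ \lim_{r\to0}\frac{\operatorname{ess\,sup}_{B_r(x)}f}{\operatorname{ess\,inf}_{B_r(x)}f}.
\]
It is at most $\sup f/\inf f$, and it equals $1$ if $f$ is continuous. The numbers $\rho_p$ of \eqref{rate} increase with $p$, and $\rho_2=1$, $\rho_3=9$, $\rho_4=17+12\sqrt2$.

\begin{theorem}[Partial regularity below the threshold]\label{T:main}
Assume {\bf (E)} or {\bf (R)}. Let $2<p<4$ and $p\le\beta$, and suppose $\omega(f^+)\,\omega(f^-)<\rho_p$. Then there are open sets $U'\subset U$ and $V'\subset V$ of full measure such that the optimal map is a homeomorphism $G:U'\to V'$. Both $G$ and $G^{-1}$ are locally H\"older continuous with exponent
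\begin{equation}\label{alpha}
\alpha=\frac{4-p}{3p-4}\quad(n\ge3),\qquad \alpha=\frac1{p-1}\quad(n=2).
\end{equation}
In particular, for $C^4$ costs and on closed manifolds, partial H\"older regularity holds whenever
\[
\omega(f^+)\,\omega(f^-)<17+12\sqrt2 .
\]
\end{theorem}

To state the converse, suppose $c$ is smooth. Recall that \Aw\ holds at $(x_0,y_0)$ if
\begin{equation}\label{A3w}
\p_s\p_t\,c(x(s),y(t))\big|_{(0,0)}=0\quad\Longrightarrow\quad -\p_s^2\p_t^2\,c(x(s),y(t))\big|_{(0,0)}\ge0
\end{equation}
for all curves through $x_0$ and $y_0$ along which $D_yc(x(s),y_0)$ and $D_xc(x_0,y(t))$ are affine. Let $\BB\subset\cl U\times\cl V$ be the relatively open set of pairs at which \eqref{A3w} fails. In setting {\bf (R)}, pairs of cut points are excluded from $\BB$.

Let $\Gamma\subset\cl U\times\cl V$ be the $c$-subdifferential of the Kantorovich potential, recalled in Section~\ref{S:background}. It is a compact set whose fibre $\Gamma[x]$ is nonempty for every $x$ and equals $\{G(x)\}$ for almost every $x$.

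\begin{definition}[Tears]\label{D:torn}
The optimal map is \emph{torn} in an open set $O\subset U$ if there are a closed coordinate ball $D\subset O$, disjoint open sets $V_1,V_2$ covering $\Gamma[D]$, and interior points $x_1,x_2$ of $D$ with $\Gamma[x_i]\subset V_i$.
\end{definition}

In this situation, compose $G$ with a smooth function equal to $1$ on $\Gamma[D]\cap V_1$ and to $0$ on $\Gamma[D]\cap V_2$. The result takes only the values $0$ and $1$ on $D$, and takes each on an open set. Hence no representative of $G$ is continuous in $O$, and $G\notin W^{1,1}(O)$.

\begin{theorem}[Dense discontinuities at the threshold]\label{T:generic}
Assume {\bf (E)} with $c$ smooth, or {\bf (R)}, and let $f^-$ be smooth. Let $0<\lambda<1/|U|<\Lambda$ with $\Lambda/\lambda\ge17+12\sqrt2$. Let $\FF$ be the set of probability densities with $\lambda\le f^+\le\Lambda$, a complete metric space for the $L^1$ distance. For a residual set of $f^+\in\FF$, the optimal map is torn in every neighbourhood of every $x\in U$ such that $\{x\}\times\Gamma[x]\subset\BB$.
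\end{theorem}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:generic}]
For Theorem~\ref{T:main}, consider the pairs $(x,y)\in\Gamma\cap(U\times V)$ such that $\Gamma$ is a single-valued $C^\alpha$ map near $x$ and $\Gamma^{-1}$ is a single-valued $C^\alpha$ map near $y$. They form the graph of a homeomorphism between open sets $U'$ and $V'$. By Theorem~\ref{T:local}, $U'$ has full measure, and hence so does $V'$.

For Theorem~\ref{T:generic}, let $O$ range over a countable base of open sets of $U$. Let $\mathscr T_O\subset\FF$ consist of the densities whose optimal map is torn in $O$. Let $\mathscr V_O$ consist of those for which $\{x\}\times\Gamma[x]\subset\BB$ for some $x\in O$. Both sets are open, by the stability property (P3) below.

Smooth densities with $\lambda<f^+<\Lambda$ are dense in $\FF$. If such a density lies in $\mathscr V_O$, the points $x\in O$ with $\{x\}\times\Gamma[x]\subset\BB$ form a nonempty open set. By (P4), this set contains a point near which $G$ is a smooth diffeomorphism. Theorem~\ref{T:tear} then shows that $f^+$ is a limit of elements of $\mathscr T_O$. Thus each $\mathscr V_O\setminus\mathscr T_O$ is nowhere dense, and the complement of their union is the required residual set.
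\end{proof}

\begin{corollary}[Optimal maps continuous on no open set]\label{C:nowhere}
In each of the following cases there are densities, with $f^-$ constant and $\sup f^+/\inf f^+\le17+12\sqrt2$, whose optimal map is torn in every nonempty open subset of $U$:
\begin{enumerate}
\item[(a)] $c$ is any smooth cost with $\det D^2_{xy}c\ne0$ which violates \Aw\ at $(x_0,y_0)$, and $U,V$ are small balls about $x_0,y_0$;
\item[(b)] $U=V$ is a closed connected manifold with a plane of negative sectional curvature at each point.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\Lambda/\lambda=\rho_4$ in Theorem~\ref{T:generic}. In case (a), $\BB=\cl U\times\cl V$. In case (b), $\BB$ contains the diagonal, because there the fourth derivative in \eqref{A3w} is a positive multiple of the sectional curvature \cite{Loeper}. When $f^+=f^-$, the set $\Gamma$ is the diagonal. By (P3), $\Gamma\subset\BB$ for all $f^+$ in an $L^1$ neighbourhood of $f^-$.
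\end{proof}

We do not claim that the exponent \eqref{alpha} is optimal for $n\ge3$, nor that the bound $\rho_\beta$ is optimal for costs of class $C^\beta$ with $\beta<4$.

\section{Background, notation, and preliminaries}\label{S:background}

We write $H[\xi]$ for the value of a quadratic form and $|E|$ for volume. Inequalities for $\det D^2u$ are meant in the sense of Alexandrov.

By Kantorovich duality there are continuous potentials $u$ on $\cl U$ and $v$ on $\cl V$ with
\[
u(x)=\max_{y\in\cl V}\{-c(x,y)-v(y)\},\qquad v(y)=\max_{x\in\cl U}\{-c(x,y)-u(x)\},
\]
such that the optimal plan is concentrated on the zero set $\Gamma$ of the \emph{gap}
\[
\Delta(x,y):=u(x)+v(y)+c(x,y)\ge0 .
\]
Conversely, a plan concentrated on such a zero set is optimal between its marginals. We write $\Gamma[E]$ and $\Gamma^{-1}[E]$ for images and preimages under this relation. We use the following facts, all symmetric in $x$ and $y$. For (P1)--(P3) see \cite[Chapters 5, 10, 14]{V} and \cite{CMS}.

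\begin{enumerate}
\item[(P1)] If $\phi$ is differentiable at $x\in U$ and $\phi+c(\cdot,y)$ has a local minimum there, then $D_xc(x,y)=-D\phi(x)$, and this equation determines $y$. Hence $\Gamma$ and $\Gamma^{-1}$ are single-valued almost everywhere, and $\int_{\Gamma[E]}f^-=\int_Ef^+$ for compact $E\subset U$.
\item[(P2)] The potential $u$ is locally semiconvex. At almost every $x$ it has a second order Taylor expansion, its subdifferential has the corresponding first order expansion, and, in setting {\bf (R)}, $G(x)$ is not a cut point of $x$.
\item[(P3)] The pair $(u,v)$ is unique up to a constant. So if $f_j^+\to f^+$ in $L^1$, the normalized potentials converge uniformly, and $\Gamma_j$ eventually lies in any given neighbourhood of $\Gamma$.
\item[(P4)] If $c$ is smooth or we are in setting {\bf (R)}, and $f^\pm$ are smooth, then $G$ is a smooth diffeomorphism between open sets of full measure \cite[Theorems 1.3 and 1.4]{DF}.
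\end{enumerate}

\subsection*{Normal coordinates}
We use the cost-exponential coordinates of \cite{FKM}. Let $(x_0,y_0)\in\Gamma\cap(U\times V)$, not a pair of cut points, and write $M=D^2_{xy}c$ and $M_0=M(x_0,y_0)$. Near $x_0$ and $y_0$ take as new coordinates
\[
M_0^{-T}\big(D_yc(x,y_0)-D_yc(x_0,y_0)\big)\qquad\text{and}\qquad D_xc(x_0,y_0)-D_xc(x_0,y),
\]
and call them $x$ and $y$ again. We allow a further change $(x,y)\mapsto(Lx,L^{-T}y)$. Replace $u,v$ by $\Delta(\cdot,y_0),\Delta(x_0,\cdot)$, and $-c$ by
\[
b(x,y):=-c(x,y)+c(x,y_0)+c(x_0,y)-c(x_0,y_0).
\]
Then $u,v\ge0$, $u(0)=v(0)=0$ and $\Delta=u+v-b$.

\begin{lemma}[The cost in normal coordinates]\label{L:normal}
If $2<p\le\min\{\beta,4\}$, then near the origin, locally uniformly in the base point,
\begin{equation}\label{costerror}
|b(x,y)-x\cdot y|\le C(|x||y|)^{p/2}.
\end{equation}
If $c$ is smooth, then $b-x\cdot y=\sum e_{ijkl}(x,y)\,x_ix_jy_ky_l$ with smooth coefficients. In that case \Aw\ fails at $(x_0,y_0)$ exactly when $\p_s^2\p_t^2b(s\xi,t\eta)|_{(0,0)}<0$ for some $\xi\perp\eta$.
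\end{lemma}

\begin{proof}
The function $b-x\cdot y$ vanishes when $x=0$ or $y=0$. In the original coordinates its mixed Hessian is $M(x,y_0)M_0^{-1}M(x_0,y)-M(x,y)$, which equals
\[
(M(x,y_0)-M_0)M_0^{-1}(M(x_0,y)-M_0)-\big[M(x,y)-M(x,y_0)-M(x_0,y)+M_0\big].
\]
Since $M\in C^{p-2}$, both terms are $O\big((|x-x_0||y-y_0|)^{(p-2)/2}\big)$. Integration gives \eqref{costerror}. The remaining claims follow from Taylor's formula, since the curves in \eqref{A3w} are lines through the origin.
\end{proof}

\subsection*{Sections of convex solutions}
We need Caffarelli's theory in the following form.

\begin{lemma}[Normalization of sections]\label{L:caff}
Given $n$ and $0<\lambda\le\Lambda$, there are $\delta\in(0,\frac14)$, $1<R_1<R_2$, $C_0$ and $\theta_0>0$ with the following property. Let $w\ge0$ be convex and continuous on $\cl B_1$, with $w(0)=0$, $w\ge\delta$ on $\p B_1$, and $\lambda\le\det D^2w\le\Lambda$ in $B_1$. Let $w^*$ be its Legendre transform. For each $\theta\le\theta_0$ there is $A\in SL(n)$ such that $\sqrt\theta A$ and $\sqrt\theta A^{-T}$ map $\cl B_{R_2}$ into $B_\delta$, and each of the functions
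\[
\theta^{-1}w(\sqrt\theta Ax),\qquad \theta^{-1}w^*(\sqrt\theta A^{-T}y)
\]
is at least $2\delta$ on $\p B_1$, is at most $C_0$ on $\cl B_{R_2}$, and has a subdifferential mapping $\cl B_1$ into $B_{R_1}$ and $\cl B_{R_1}$ into $B_{R_2}$.
\end{lemma}

\begin{proof}
Put $S_t=\{w<t\}$. By \cite{C90,C91} (see also \cite[Chapters 3 and 5]{Gut}), there are $C,\gamma>0$ depending only on $n,\lambda,\Lambda$ such that for $t\le\delta/C$,
\[
C^{-1}t^{n/2}\le|S_t|\le Ct^{n/2},\qquad -S_t\subset CS_t,\qquad (\tfrac12+\gamma)S_t\subset S_{t/2}\subset(1-\gamma)S_t .
\]
By John's lemma, choose $A$ so that $\sqrt\theta AB_1$ is comparable to $S_\theta$. Iterating the last inclusions shows that $\sqrt\theta\|A^{\pm1}\|\to0$ uniformly as $\theta\to0$. It also bounds the first rescaled function above and below by universal powers of $|x|$, with exponents greater than one, on a ball whose radius tends to infinity as $\theta\to0$. Such bounds pass to the Legendre transform, and they control subgradients. They determine $\delta,R_1,R_2,C_0$, after which $\theta_0$ is chosen.
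\end{proof}

\section{A four-point maximum principle for the Monge--Amp\`ere equation}\label{S:four}

\begin{theorem}[Sharp product estimate for dual sections]\label{T:four}
Let $p>2$. Let $u,v\ge0$ be continuous convex functions on $\cl B_1\subset\R^n$ with $u(0)=v(0)=0$, $u(x)+v(y)\ge x\cdot y$, and $u,v\ge\delta>0$ on $\p B_1$. Suppose that in $B_1$
\[
\det D^2u\le\Lambda_1,\qquad\det D^2v\le\Lambda_2,\qquad\text{where }\ \Lambda_1\Lambda_2<\rho_p=\cot^4\frac\pi{2p}.
\]
Then, with $C$ depending only on $n,p,\delta$ and $\Lambda_1\Lambda_2$,
\begin{equation}\label{product}
(|x||y|)^{p/2}\le C\big(u(x)+v(y)+|x\cdot y|\big)\qquad\text{for all }x,y\in B_1 .
\end{equation}
\end{theorem}

The comparison function is built from
\begin{equation}\label{F}
F(s,t):=\Re(s+ikt)^p\quad\text{on }\{|t|\le s\},\qquad k:=\tan\frac\pi{2p}=\rho_p^{-1/4}.
\end{equation}
It is positive inside this sector and zero on its sides, and for $s>0$ it satisfies $F_{ss}>0$ and $F_{tt}=-k^2F_{ss}$. We put $g(m):=F(1,m)$ for $|m|\le1$.

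We also use the geometric mean $A\#B=A^{1/2}(A^{-1/2}BA^{-1/2})^{1/2}A^{1/2}$ of positive definite matrices, extended to nonnegative ones by monotone limits \cite{Ando}, \cite[Chapter 4]{Bhatia}. It is symmetric, monotone and superadditive in $(A,B)$. It commutes with inversion, orthogonal conjugation and direct sums. It satisfies $\det(A\#B)^2=\det A\det B$, and $C(A\#B)C\le(CAC)\#(CBC)$ for symmetric $C$.

\begin{lemma}[Geometric means preserve the second order condition]\label{L:mean}
Let $\mathcal Q$ be a quadratic form on $\R^N\times\R^N$ which is nonnegative on each of the two factors. If $A,A'$ are block diagonal for this splitting and $A,A'>\mathcal Q$, then $A\#A'>\mathcal Q$.
\end{lemma}

\begin{proof}
Write $\mathcal Q=P+C$, with $P\ge0$ block diagonal and $C$ off-diagonal. Put $B=A-P$ and $B'=A'-P$. Changing the sign of the second variable shows $B>\pm C$. Equivalently, $B>0$ and $CB^{-1}C\le\vartheta B$ for some $\vartheta<1$. The same holds for $B'$, and we may use the same $\vartheta$. Hence
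\[
C(B\#B')^{-1}C\le(CB^{-1}C)\#(CB'^{-1}C)\le\vartheta\,B\#B',
\]
so $B\#B'>C$. By superadditivity, $A\#A'\ge B\#B'+P>\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:four}]
\emph{Step 1: the four-point function.}
Choose $\e\in(0,1)$ with $(1+\e)^{2n}\Lambda_1\Lambda_2<\rho_p$, and set $\kappa=\e\delta/(2\max g)$. Fix orthogonal unit vectors $e,e'$. For four points $x^\pm=\bar x\pm X$ and $y^\pm=\bar y\pm Y$ of $\cl B_1$, and for $m\in[-1,1]$, put $\sigma=e\cdot X$, $\tau=e'\cdot Y$, and
\begin{gather*}
\Psi:=\bar x\cdot\bar y+m\,X\cdot Y+\kappa\,(\sigma_+\tau_+)^{p/2}g(m),\\
\Phi:=\tfrac{1+\e}2\big(u(x^+)+u(x^-)+v(y^+)+v(y^-)\big)-\Psi .
\end{gather*}
We claim that $\Phi\ge0$. This implies the theorem. Indeed, take $x^+=x\neq0$, $y^+=y$, $x^-=y^-=0$ and $m=0$. Let $e=x/|x|$, and choose $e'$ so that $y\in\R e+\R_+e'$. The claim bounds $((e\cdot x)(e'\cdot y))^{p/2}$ by the right side of \eqref{product}, and $|x||y|\le(e\cdot x)(e'\cdot y)+|x\cdot y|$.

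The quantity $\bar x\cdot\bar y+mX\cdot Y$ is the average of the four products $x^\pm\cdot y^\pm$, with weight $(1+m)/4$ for equal signs and $(1-m)/4$ for opposite signs. Therefore
\[
\Phi\ge\tfrac\e2\big(u(x^+)+u(x^-)+v(y^+)+v(y^-)\big)-\kappa(\sigma_+\tau_+)^{p/2}g(m).
\]
So wherever $\Phi<0$, all four points are interior, $|m|<1$, and $\sigma,\tau>0$.

\emph{Step 2: the second order condition.}
Suppose $\min\Phi<0$. For small $\e'>0$, the function $\Phi-\e'\sum(|x^\pm|^2+|y^\pm|^2)$ attains its minimum at a point where $\Phi<0$. At this point $\Psi$ is smooth, $\p_m\Psi=0$ and $\p_m^2\Psi<0$. Let $\mathcal Q$ be the quadratic form on $\R^{4n}$ obtained by maximizing $D^2\Psi$ over the increment of $m$. Since $p\ge2$, the function $\Psi$ is convex in $(x^+,x^-)$, and also in $(y^+,y^-)$. Hence $\mathcal Q$ is nonnegative on each of these two factors.

Apply the theorem on sums \cite[Theorem 3.2]{CIL} in the five variables $x^\pm,y^\pm,m$, with its free parameter much smaller than $\e'$, and insert the maximizing increment of $m$. We obtain matrices $H^\pm$ and $K^\pm$, in the closed second order subjets of $(1+\e)u$ at $x^\pm$ and of $(1+\e)v$ at $y^\pm$, such that
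\begin{equation}\label{second}
\mathcal A:=\tfrac12\,(H^+\oplus H^-\oplus K^+\oplus K^-)>\mathcal Q .
\end{equation}
In particular these matrices are positive definite. An Alexandrov supersolution is a viscosity supersolution \cite[Section 1.3]{Gut}, so
\begin{equation}\label{dets}
\det H^+\det H^-\det K^+\det K^-\le\big((1+\e)^{2n}\Lambda_1\Lambda_2\big)^2<k^{-8}.
\end{equation}

\emph{Step 3: symmetrization.}
Let $2w=X\cdot Y$ at the minimum point. In $x$-space use the basis $b_2=e'/\tau$, $b_1=X-wb_2$, completed by a basis $b_3,\dots,b_n$ of $\{e,Y\}^\perp$. In $y$-space use the dual basis. This change preserves $x\cdot y$ and the product in \eqref{dets}. In the new coordinates the minimum point has $X=(1,w,0,\dots,0)$ and $Y=(w,1,0,\dots,0)$, and near it
\[
\Psi=\bar x\cdot\bar y+mX\cdot Y+\kappa'(X_1Y_2)^{p/2}g(m),\qquad\kappa'>0 .
\]
Let $J$ exchange the first two coordinates of $\R^n$. The form $\mathcal Q$ is invariant under three commuting orthogonal involutions of the increments:
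\begin{enumerate}
\item[(i)] exchanging $x^+$ with $x^-$ and $y^+$ with $y^-$ (the increment of $m$ changes sign);
\item[(ii)] reversing the coordinates $3,\dots,n$ of all four vectors;
\item[(iii)] $(x^\pm,y^\pm)\mapsto(Jy^\pm,Jx^\pm)$.
\end{enumerate}
For each such involution $S$ in turn, replace $\mathcal A$ by $\mathcal A\#(S\mathcal AS)$. This preserves the form of $\mathcal A$ as a sum of four blocks, its determinant, and, by Lemma~\ref{L:mean}, the inequality \eqref{second}. The result is invariant under all three involutions. So we may assume
\[
H^\pm=H=H'\oplus H'',\qquad K^\pm=JHJ,
\]
where $H'$ acts on the first two coordinates. Now \eqref{dets} reads $\det H'\det H''<k^{-2}$.

\emph{Step 4: two test vectors.}
In \eqref{second}, give $\bar x$ and $\bar y$ the same increment in the last $n-2$ coordinates, keeping $X$ and $Y$ fixed. This yields $H''\ge I$.

Next keep $\bar x,\bar y$ fixed, and give $X,Y,m$ the increments $(\xi_1,\xi_2,0)$, $(\xi_2,\xi_1,0)$, $\mu$. On $\{X_1=Y_2=s\}$ the last term of $\Psi$ equals $\kappa'F(s,sm)$. With $\nu=m\xi_1+\mu$, and with derivatives of $F$ taken at $(1,m)$, we get
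\[
2H'[\xi_1,\xi_2]\ge4\xi_2\nu+\kappa'D^2F[\xi_1,\nu]+2(2w+\kappa'F_t)\,\xi_1\mu .
\]
The last term vanishes, because $2w+\kappa'F_t=\p_m\Psi=0$. Put $a=\kappa'F_{ss}/2>0$ and $a'=\kappa'F_{st}/2$. Maximizing over $\nu$ gives
\[
H'[\xi_1,\xi_2]\ge a\,\xi_1^2+\frac{(\xi_2+a'\xi_1)^2}{k^2a}.
\]
The form on the right has determinant $k^{-2}$. Hence $\det H'\det H''\ge k^{-2}$, a contradiction.
\end{proof}

\begin{remark}[Sharpness]\label{R:sharp}
Extend $F$ to the plane by
\begin{equation}\label{reflect}
F(-s,t)=F(s,t),\qquad F(t,s)=-F(s,t).
\end{equation}
The extension is $C^{1,1}_{loc}$, convex in $s$ and concave in $t$, and $-F_{ss}/F_{tt}$ takes the two values $k^{\pm2}$. With $x=(x_1,x_2,x')$, the convex function $u(x)=\max_t\{F(x_1,t)+tx_2\}+|x'|^2/2$ therefore has $\det D^2u\in\{k^2,k^{-2}\}$. It satisfies $u(se_1)=u^*(se_2)=|s|^p$. So when $\Lambda_1\Lambda_2=\rho_p$, the estimate \eqref{product} fails for every exponent smaller than $p$.
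\end{remark}

\section{Partial H\"older regularity below the threshold}\label{S:below}

Throughout this section $p$ is as in Theorem~\ref{T:main}. Consider normal coordinates on $B_{r_0}\times B_{r_0}$ in which the densities, taken with respect to Lebesgue measure in these coordinates, satisfy
\begin{equation}\label{pinch}
\lambda\le f^+(x)/f^-(y)\le\Lambda,\qquad\Lambda/\lambda<\rho_p .
\end{equation}
Let $\delta,R_1,R_2$ be given by Lemma~\ref{L:caff}. A \emph{frame} is a pair $(L,h)$, where $h>0$ and $L$ is a matrix with $\det L=h^{n/2}$. Put $L^*=hL^{-T}$. To work \emph{in the frame} means to substitute $Lx,L^*y$ for $x,y$ and to divide $u,v,b$ by $h$. This preserves \eqref{pinch}.

\begin{definition}[Good frames]
A frame is \emph{good} if $L\cl B_{R_2}$ and $L^*\cl B_{R_2}$ lie in $B_{r_0}$ and, in the frame, $u,v>\delta$ on $\p B_1$ and both $\Gamma$ and $\Gamma^{-1}$ map $\cl B_1$ into $B_{R_1}$ and $\cl B_{R_1}$ into $B_{R_2}$.
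\end{definition}

Here $\Gamma$ is the full relation on $\cl U\times\cl V$. Thus the definition also excludes partners outside the coordinate charts.

\begin{lemma}[Good frames propagate]\label{L:step}
There are $\theta,\eta\in(0,1)$, depending only on $n,p,\lambda,\Lambda$, such that the following holds. If $(L,h)$ is good and $|b-x\cdot y|\le\eta$ on $\cl B_{R_2}\times\cl B_{R_2}$ in this frame, then $(\sqrt\theta LA,\theta h)$ is good for some $A\in SL(n)$ with
\begin{equation}\label{Abound}
\theta\,\|A\|\,\|A^{-1}\|\le\theta^{2/p}.
\end{equation}
\end{lemma}

\begin{proof}
We fix $\theta$ below. Suppose the statement fails for a sequence of problems with $\eta_j\to0$, each written in its own good frame. On $\cl B_{R_1}$ we have $u_j=\max_{y\in\cl B_{R_2}}(b_j(\cdot,y)-v_j(y))$, so $u_j$ is within $\eta_j$ of a convex $R_2$-Lipschitz function. The same is true of $v_j$. Along a subsequence, $u_j$ and $v_j$ converge uniformly on $\cl B_{R_1}$ to convex functions $u,v\ge0$. These vanish at $0$, are at least $\delta$ on $\p B_1$, and satisfy $u(x)+v(y)\ge x\cdot y$.

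If $(x_j,y_j)\in\Gamma_j$ converges to $(x,y)$ with $x\in B_{R_1}$, then $y\in\p u(x)$. Moreover
\begin{equation}\label{limitdual}
u(x)=\max_{y\in\cl B_{R_1}}\{x\cdot y-v(y)\}\qquad\text{for }x\in\cl B_1 .
\end{equation}
The symmetric statements hold for $v$.

We claim that $\lambda\le\det D^2u\le\Lambda$ in $B_1$. For compact $E\subset B_1$, (P1) and \eqref{pinch} give $\lambda|E|\le|\Gamma_j[E]|\le\Lambda|E|$. All limit points of $\Gamma_j[E]$ lie in $\p u(E)$, so $|\p u(E)|\ge\lambda|E|$. For the upper bound, let $y\in\p u(x)$ with $x\in E$. By \eqref{limitdual} and the convexity of $v$, we have $y\in\cl B_{R_1}$ and $x\in\p v(y)$. For almost every such $y$, the function $v$ is differentiable at $y\in B_{R_1}$, and then $\Gamma_j^{-1}[y]\to x$. Thus $y\in\Gamma_j[E']$ for large $j$, whenever $E'\subset B_1$ is a compact neighbourhood of $E$. Fatou's lemma gives $|\p u(E)|\le\Lambda|E'|$, and the claim follows. In the same way, $\det D^2v\le1/\lambda$ in $B_1$.

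Let $A$ be given by Lemma~\ref{L:caff} for $w=u|_{\cl B_1}$. If $|y|<\delta$, the concave function $x\cdot y-u(x)$ is negative on $\p B_1$ and zero at the origin. Hence $v=w^*$ on $B_\delta$. Choose $p'\in(2,p)$ with $\Lambda/\lambda<\rho_{p'}$. Theorem~\ref{T:four}, applied to $x\in\sqrt\theta A\cl B_1$ and $y\in\sqrt\theta A^{-T}\cl B_1$, gives
\[
\big(\theta\|A\|\|A^{-1}\|\big)^{p'/2}\le C(2C_0+1)\,\theta .
\]
We fix $\theta\le\theta_0$ so small that this implies \eqref{Abound}. The choice depends only on $n,p,\lambda,\Lambda$. Finally, the conclusions of Lemma~\ref{L:caff}, the uniform convergence of $u_j,v_j$, and the description of limit points of $\Gamma_j$ show that the new frame is good for large $j$. This is a contradiction.
\end{proof}

\begin{theorem}[H\"older continuity near almost every point]\label{T:local}
Under the hypotheses of Theorem~\ref{T:main}, for almost every $\bar x\in U$, the relations $\Gamma$ and $\Gamma^{-1}$ are single-valued $C^\alpha$ maps near $\bar x$ and near $\bar y=G(\bar x)\in V$ respectively.
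\end{theorem}

\begin{proof}
We may assume that (P2) holds for $u$ at $\bar x$ and for $v$ at $\bar y\in V$. In normal coordinates at $(\bar x,\bar y)$ there are then symmetric $H,K\ge0$ with
\[
u=\tfrac12H[x]+o(|x|^2),\quad v=\tfrac12K[y]+o(|y|^2),\quad\Gamma[x]=Hx+o(|x|),\quad\Gamma^{-1}[y]=Ky+o(|y|).
\]
Hence $KH=I$, and after a linear change $H=K=I$.

Normal coordinates depend continuously, in $C^1$, on the base point. By the hypothesis on the contrasts, we can fix $r_0,\lambda,\Lambda$ such that \eqref{costerror} and \eqref{pinch} hold for all base points in $\Gamma$ near $(\bar x,\bar y)$. For small $h_0$, the expansions above show that $(\sqrt{h_0}I,h_0)$ is good at $(\bar x,\bar y)$. Since $\Gamma$ is compact and the defining conditions are open, this frame is good at all base points in $\Gamma$ close enough to $(\bar x,\bar y)$.

Fix such a base point and apply Lemma~\ref{L:step} repeatedly. Put $\gamma=\frac2p-\frac12$ if $n\ge3$, and $\gamma=\frac1p$ if $n=2$. For $A\in SL(n)$ we have $\|A^{\pm1}\|\ge1$, and the two norms are equal if $n=2$. So by \eqref{Abound} the successive frames $(L_j,h_j)$, with $h_j=\theta^jh_0$, satisfy
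\[
\|L_j\|\,\|L_j^*\|\le h_0\theta^{2j/p},\qquad\|L_j\|,\ \|L_j^*\|\le\sqrt{h_0}\,\theta^{j\gamma}.
\]
By \eqref{costerror}, in the $j$th frame we have
\[
|b-x\cdot y|\le Ch_j^{-1}\big(R_2^2\,h_0\theta^{2j/p}\big)^{p/2}=CR_2^p\,h_0^{p/2-1}\qquad\text{on }\cl B_{R_2}\times\cl B_{R_2}.
\]
This is at most $\eta$ if $h_0$ was chosen small, so the iteration never stops.

The ellipsoid $L_j\cl B_1$ contains the ball of radius $h_j/\|L_j^*\|\ge\sqrt{h_0}\,\theta^{j(1-\gamma)}$. Its image under $\Gamma$ lies in the ball of radius $R_1\sqrt{h_0}\,\theta^{j\gamma}$. Thus $|y|\le C|x|^{\gamma/(1-\gamma)}$ for all small $x$ and all $y\in\Gamma[x]$, uniformly in the base point. The same holds for $\Gamma^{-1}$. Since $\gamma/(1-\gamma)=\alpha$, the theorem follows.
\end{proof}

\section{An explicit tear for a model cost}\label{S:model}

The rest of the paper shows that $\rho_4$ is optimal. Write $x=(x_1,x_2,x')$ and $y=(y_1,y_2,y')$, and let
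\[
b^0(x,y):=x\cdot y-2x_1^2y_2^2 .
\]
We describe solutions for the cost $-b^0$ by a partial Legendre transform, in the variables $(s,t,z)=(x_1,y_2,x')$. Put $r^2=s^2+t^2$. When $n=2$, the variable $z$ is absent and should be read as $0$.

Let $Z(s,t,z)$ be convex and superlinear in $(s,z)$, and let $W(s,t,z)$ be concave in $t$, with $-W$ superlinear in $t$. Assume both are $C^{1,1}_{loc}$. They \emph{generate} the potentials
\[
u(x)=\max_t\{W(x_1,t,x')+tx_2\},\qquad v(y)=\max_{s,z}\{sy_1+z\cdot y'-Z(s,y_2,z)\}
\]
and the maps $\mathbf x=(s,-W_t,z)$ and $\mathbf y=(Z_s,t,D_zZ)$. With $Z$ and $W$ evaluated at $(s,t,z)=(x_1,y_2,x')$,
\begin{equation}\label{gap}
u+v-b^0=\big[u-W-tx_2\big]+\big[v+Z-sy_1-z\cdot y'\big]+\big[W-Z+2s^2t^2\big].
\end{equation}
The first two brackets are nonnegative, and both vanish exactly when $(x,y)=(\mathbf x,\mathbf y)(s,t,z)$. We write
\[
A:=Z_{ss},\qquad B:=-W_{tt}.
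\]
The Jacobians of $\mathbf x$ and $\mathbf y$ are $B$ and $\det D^2_{(s,z)}Z$. Define
\[
P:=s^2t^2+\tfrac16(s^4-t^4),\quad Q:=\tfrac12(s^2-t^2),\quad Z^0:=P+Q+\tfrac12|z|^2,\quad W^0:=Z^0-2s^2t^2 .
\]
For this pair $A=B=1+2r^2$. It generates smooth potentials $u^0,v^0$, with $u^0=\frac12|x|^2+O(|x|^4)$, and a volume-preserving diffeomorphism $G^0=\mathbf y\circ\mathbf x^{-1}$ of $\R^n$. By \eqref{gap}, the gap $\Delta^0=u^0+v^0-b^0$ satisfies $\Delta^0(\mathbf x(\xi),\mathbf y(\xi'))\ge\frac12|\xi-\xi'|^2$. In particular, $\Delta^0\to\infty$ when one variable tends to infinity and the other stays bounded.

\begin{proposition}[A small change of density tears the model]\label{P:torn}
Let $\eta>0$. There are locally Lipschitz functions $u^1,v^1$ and a $C^1$ diffeomorphism $G^1$ between open sets of full measure in $\R^n$, equal to $u^0,v^0,G^0$ outside a compact set, such that:
\begin{enumerate}
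\item[(a)] $|\det DG^1-1|\le\eta$;
\item[(b)] $\Delta^1:=u^1+v^1-b^0\ge0$, both projections of its zero set $\Gamma^1$ onto $\R^n$ are proper and surjective, and $\Gamma^1[x]=\{G^1(x)\}$ on the domain of $G^1$;
\item[(c)] $\Gamma^1[0]=\{e_2,-e_2\}$, and both points are limits of values $G^1(x)$ with $x\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a planar family with a hole.}
Let $\zeta=s+it=re^{i\vartheta}$. For $m\in\R$ put $q=r^2+m$ and
\[
Z_m(s,t):=\begin{cases}
P+mQ,& m\ge0,\\
P+mQ+\frac16m^3\Re\zeta^{-2},& m<0<q,\\
-t^4-2mt^2-\frac12m^2,& q\le0 .
\end{cases}
\]
We call $\{q\le0\}$ the \emph{hole}. The second expression minus the third equals
\[
q^2\,\frac{t^2}{r^2}+q^3\,\frac{s^2-t^2}{6r^4},
\]
and $|m|<r^2$ in the second region. Hence $Z_m$ is $C^{1,1}_{loc}$ jointly in $(s,t,m)$, and it is $C^2$ outside the hole. With $q_-=\max\{-q,0\}$, direct substitution gives
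\[
W_m(s,t):=Z_m(s,t)-2s^2t^2+q_-^2=-Z_m(t,s).
\]
For the pair $(Z_m,W_m)$ we have $A=B$ in all three regions, with the respective values
\[
2r^2+m,\qquad 2r^2+m+m^3\Re\zeta^{-4},\qquad0 .
\]
We claim that $A>0$ outside the hole, and that
\begin{equation}\label{mixed}
(\p_s\p_mZ_m)^2\le4A .
\end{equation}
This is clear in the first and third regions. In the second we may take $m=-1$, by homogeneity. Then $r>1$ and
\[
A\ge2(r^2-1)+2r^{-4}\sin^22\vartheta,\qquad\p_s\p_mZ_m=(r-r^{-3})\cos\vartheta+2r^{-3}\sin2\vartheta\sin\vartheta .
\]
Since $(r-r^{-3})^2\le2(r^2-1)$, the claim follows.

\emph{Step 2: localization.}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $2\le L\ll L'$, put $m(z)=1-2\chi(|z|/L')$ and
\[
Z^1:=Z^0+\chi(r/L)\,(Z_{m(z)}-Z_1),\qquad W^1:=Z^1-2s^2t^2+(r^2+m(z))_-^2 .
\]
This pair equals $(Z^0,W^0)$ outside a compact set. We have $A=B$ for $r\le L$. For $r\ge L$ we have $A,B=2r^2+O(1)$, with a constant independent of $L$. By \eqref{mixed},
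\[
|D_zZ^1_s|^2\le C_L\,A/L'^2,\qquad|D^2_{zz}Z^1-I|\le C_L/L'^2 .
\]
Take $L$ large and then $L'$ large. Then $Z^1$ is convex in $(s,z)$ and $W^1$ is concave in $t$. Outside the hole $\{r^2+m(z)\le0\}$ the corresponding Hessians are definite, and $\det D^2_{(s,z)}Z^1/B$ is within $\eta$ of $1$. Almost everywhere in the hole, both Jacobians vanish.

The maps $\mathbf x$ and $\mathbf y$ are locally Lipschitz, proper and onto. By the area formula they send the hole to null sets. By convexity and concavity, a point outside the hole is the only preimage of its image under either map. So $G^1=\mathbf y\circ\mathbf x^{-1}$ is a $C^1$ diffeomorphism between open sets of full measure, and it satisfies (a). Let $u^1,v^1$ be the generated potentials. By \eqref{gap}, $\Delta^1\ge0$, and $\Gamma^1$ is the image of $\{r^2+m(z)\ge0\}$ under $(\mathbf x,\mathbf y)$. This gives (b), since the projections of $\Gamma^1$ are closed and dense.

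Finally $m=-1$ near $z=0$, and $W^1_t(0,t,0)=0$ exactly when $|t|\le1$. So the only points of $\{r^2+m\ge0\}$ with $\mathbf x=0$ are $(0,\pm1,0)$, where $\mathbf y=\pm e_2$. They are limits of the points $(0,\pm t,0)$ with $t\downarrow1$, which lie outside the hole. This proves (c).
\end{proof}

\section{Reaching the model with critical contrast}\label{S:cascade}

In this section $C$ and $c_0$ denote large and small positive constants. Given $0<K_-<1<K_+$, define the \emph{slack} of a function $N(s,t)$ by
\[
\mathcal S[N]:=\min\{-K_+N_{tt}-N_{ss},\ N_{ss}+K_-N_{tt}\}.
\]
It is a concave, positively homogeneous and Lipschitz function of $D^2N$, and $\mathcal S[Q]>0$. We will use \emph{logarithmic cutoffs}: smooth radial functions passing from $0$ to $1$ so slowly in $\log r$ that $r^j|D^j\cdot|$, for $j=1,2$, is as small as we wish.

\begin{lemma}[From quadratic to quartic growth]\label{L:profile}
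If $K_+/K_-\ge\rho_4$, there is $N\in C^{1,1}(\R^2)$, equal to $Q$ for $r\ge\frac12$, such that almost everywhere
\[
|D^jN|\le Cr^{2-j}\min\{r,1\}^2\quad(j=0,1,2),\qquad\mathcal S[N]\ge c_0\min\{r,1\}^3 .
\]
\end{lemma}

\begin{proof}
Shrinking the interval $(K_-,K_+)$, we may assume $K_+/K_-=\rho_4$. After a dilation of $t$, we may assume $K_\pm=k^{\mp2}$, where $k^2=\tan^2\frac\pi8=3-2\sqrt2$. Then $Q$ is replaced by a quadratic form $\tilde Q$ of positive slack. For $p=4$, the function \eqref{F} is $F=s^4-6k^2s^2t^2+k^4t^4$. Put
\[
N_0:=F(s,t)/(1+s)^2\qquad\text{on }\{|t|\le s\},
\]
and extend $N_0$ by the symmetries \eqref{reflect}. It vanishes on the diagonals, so it is $C^{1,1}$, and it obeys the stated upper bounds.

In the sector, let $w=s/(1+s)$ and $m=t/s$, and evaluate $F$ and its derivatives at $(1,m)$. Then
\[
A:=\p_s^2N_0=w^2(F_{ss}-4wF_s+6w^2F),\qquad B:=-\p_t^2N_0=k^2w^2F_{ss}\le12k^2w^2 .
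\]
Since $F_s=4F-mF_t\ge4F$ and $F_s=4-12k^2m^2>1$, we have
\[
k^{-2}B-A=w^3(4F_s-6wF)\ge\tfrac52w^3 .
\]
Treating $w\le\frac13$ and $w\ge\frac13$ separately, we also find
\[
A/w^2=12-16w+6w^2-12k^2m^2(1-w)(1-3w)+6k^4w^2m^4\ge2 .
\]
Hence $A-k^2B\ge(2-12k^4)w^2\ge w^2$. Reflection in a diagonal exchanges $A$ and $B$. So $\mathcal S[N_0]\ge c_0\min\{r,1\}^3$ in the whole plane.

In $\{r\ge1\}$, pass from $N_0$ to $\tilde Q$ with a logarithmic cutoff. By concavity of $\mathcal S$, the slack stays bounded below there. A rescaling $N\mapsto M^{-2}N(M\,\cdot)$ with $M$ large finishes the proof.
\end{proof}

For the rest of the paper we make the following assumption.

\medskip\noindent
{\bf (H)} The data $c,f^-,\lambda,\Lambda,\FF$ are as in Theorem~\ref{T:generic}. The density $f^+\in\FF$ is smooth, $\lambda<f^+(x_0)<\Lambda$, the optimal map $G$ is a smooth diffeomorphism near $x_0$, and $(x_0,y_0)\in\BB$, where $y_0=G(x_0)\in V$.

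\medskip
Take normal coordinates at $(x_0,y_0)$ in which $u=\frac12|x|^2+O(|x|^3)$. Rotate so that the vectors $\xi,\eta$ of Lemma~\ref{L:normal} point along $e_1,e_2$. After dilating both variables by a common factor and multiplying the cost by a constant, we have
\begin{equation}\label{E}
b=b^0+E,\qquad E=\sum e_{ijkl}(x,y)\,x_ix_jy_ky_l,\qquad e_{1122}(0,0)=0 .
\end{equation}
By the \emph{blow-up at scale $\ell$} we mean the substitution
\[
x\to(\ell x_1,\ell^3x_2,\ell^2x'),\qquad y\to(\ell^3y_1,\ell y_2,\ell^2y'),
\]
with potentials, gaps and $b$ divided by $\ell^4$. It fixes $b^0$, and by \eqref{E} the rescaled $b$ tends to $b^0$ in $C^\infty_{loc}$ as $\ell\to0$. Points outside the charts are assigned infinite norm.

\begin{proposition}[The model arises as a blow-up]\label{P:cascade}
Assume {\bf (H)} and fix a sufficiently small $R>0$. For $0<\ell<1$ there are densities $f_\ell\in\FF$, equal to $f^+$ outside $B_{4R}$, whose optimal maps $G_\ell$ and gaps $\Delta_\ell$ have the following properties after blow-up at scale $\ell$.
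\begin{enumerate}
\item[(a)] As $\ell\to0$, we have $\Delta_\ell\to\Delta^0$, $G_\ell\to G^0$ and $f_\ell\to f^+(x_0)$, locally uniformly.
\item[(b)] For each $M$ there is $M'\ge M$ such that, for small $\ell$, the conditions $\Delta_\ell(x,y)\le M$ and $\min\{|x|,|y|\}\le M$ imply $\max\{|x|,|y|\}\le M'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants in Steps 1--3 are independent of $R$ and $\ell$. Put $K_-=\lambda/f^+(x_0)$ and $K_+=\Lambda/f^+(x_0)$. Let $\tilde u$ be a smooth function with small gradient near the origin, and define $y(x)$ by $D_xb(x,y)=D\tilde u(x)$. Where the form
\[
\mathcal H:=D^2\tilde u-D^2_{xx}b(x,y(x))
\]
is positive definite, the map $y(x)$ has positive Jacobian and pulls $f^-$ back to the density $j(x,y)\det\mathcal H$. Here $j$ is a fixed smooth positive function. Taking $\tilde u=u$ shows $j(0,0)=f^+(x_0)$.

\emph{Step 1: the generating function.}
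Let $a=\min\{r/R^2,1\}$. There is a smooth function $N_R(s,t)$, equal to $Q$ for $r\ge R^2$ and to $0$ near the origin, such that
\[
|D^jN_R|\le Cr^{2-j}a^2\quad(j\le2),\qquad\mathcal S[N_R]\ge c_0a^3-CR^2r^2 .
\]
To obtain it, multiply $R^4N(\cdot/R^2)$ by a logarithmic cutoff which vanishes near $0$, equals $1$ for $r\ge R^8$, and has $r^j|D^j\cdot|\le R^6$ for $j=1,2$. Note that $a^3\le R^2r^2$ for $r\le R^8$. Then mollify radially at a very small scale. This leaves the harmonic polynomial $Q$ unchanged and, by concavity of $\mathcal S$, preserves the bounds.

Let $\psi$ be smooth and nondecreasing, with $\psi(\tau)=\tau$ for $\tau\le\frac12$ and $\psi(\tau)=1$ for $\tau\ge1$. Put $\phi(z)=\ell^2+(1-\ell^2)\psi(|z|^2/R^2)$ and
\[
Z:=P+(1-\phi)N_R+\phi\,Q+\tfrac12|z|^2,\qquad W:=Z-2s^2t^2 .
\]
Outside $\{r\le R^2,\ |z|\le R\}$ this pair equals $(Z^0,W^0)$. Set
\[
\Sigma:=r^2+\phi+a^3,\qquad T:=r^2+\phi+a^2,\qquad d:=r+|z| .
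\]
The quartic terms $P$ and $P-2s^2t^2$ contribute $2r^2$ to $A$ and to $B$, and $\phi Q$ contributes $\phi$ to each. So for small $R$,
\begin{equation}\label{slack}
K_-B+c_0\Sigma\le A\le K_+B-c_0\Sigma,\qquad c_0\Sigma\le A,B\le CT .
\end{equation}
Thus $\mathbf x=(s,-W_t,z)$ is a diffeomorphism of $\R^n$, and $\tilde u(x):=\max_t\{W(x_1,t,x')+tx_2\}$ is smooth. It equals $u^0$ for $|x|\ge2R$, and $|x|\le4R$ implies $d\le10R$.

\emph{Step 2: the density for the true cost.}
Let $d\le10R$. Then $r\le CRa$ and $|z|\le CR\sqrt\phi$. It follows that
\begin{equation}\label{small}
d^2\le C\Sigma,\qquad d|z|+dT\le CR\,\Sigma,\qquad a^2T\le\Sigma .
\end{equation}
Derivatives of $\phi$ occur only where $r\le R^2$, and there $r=R^2a$. Hence
\begin{gather*}
|W_s|+|W_t|\le CrT,\qquad|D_zW|\le C|z|,\qquad|W_{st}|\le CT,\\
|D_zZ_s|+|D_zW_t|\le CRa\sqrt\phi,\qquad|D^2_{zz}Z-I|\le CR^2a^2 .
\end{gather*}
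Since $D\tilde u=(W_s,t,D_zW)$ and $D_xb=y+O(|x||y|^2)$, we obtain $|x|+|y|\le Cd$ and
\[
y_2=t+O(d^3),\qquad|y_1|+|y'|\le C(rT+|z|+d^3).
\]
Express $\mathcal H$ in the increments $(\dot s,\dot t,\dot z)$ of $(s,t,z)$. We have $D^2\tilde u[\dot x]=D^2_{(s,z)}W[\dot s,\dot z]+B\dot t^2$, and therefore
\[
\mathcal H=D^2_{(s,z)}Z[\dot s,\dot z]+B\dot t^2+4(y_2^2-t^2)\dot s^2-D^2_{xx}E[\dot x].
\]
Here $y_2^2-t^2=O(d^4)=O(R\Sigma)$. By \eqref{E} and \eqref{small},
\[
|E_{x_1x_1}|\le Cd\,(|y_1|+|y'|)+Cd^3\le CR\,\Sigma .
\]
The other entries of $D^2_{xx}E$ are $O(d^2)$. Since $|\dot x_2|\le CT(|\dot s|+|\dot t|)+C|\dot z|$, they contribute at most
\[
C(d^2T+d^3)(\dot s^2+\dot t^2)+Cd\,|\dot z|^2 .
\]
The mixed terms of $Z$ contribute at most $CR(\phi\,\dot s^2+a^2|\dot z|^2)$. Altogether,
\[
\big|\mathcal H-(A\dot s^2+B\dot t^2+|\dot z|^2)\big|\le CR\,\Sigma\,(\dot s^2+\dot t^2)+C(d+Ra^2)|\dot z|^2 .
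\]
So $\mathcal H>0$. By \eqref{slack} and \eqref{small}, $d+Ra^2\le CR\Sigma/B$. The Jacobian of $\mathbf x$ is $B$, and $j(x,y)/j(0,0)=1+O(d)$. Hence, computing the determinant in the $x$ variables,
\[
\frac{j(x,y)\det\mathcal H}{f^+(x_0)}=\frac AB+O\Big(\frac{R\,\Sigma}B\Big).
\]
By \eqref{slack}, this lies in $(K_-,K_+)$ when $R$ is small.

\emph{Step 3: gluing and optimality.}
Let $u_\ell=u+\chi(x/R)(\tilde u-u)$, where $\chi$ is a fixed cutoff equal to $1$ on $B_3$ and supported in $B_4$. For $3R\le|x|\le4R$ we have $\tilde u=u^0$. So there $Du_\ell=O(R)$ and $D^2u_\ell=I+O(R)$, and the pulled-back density is $f^+(x_0)+O(R)\in(\lambda,\Lambda)$. Also $|u_\ell-u|\le CR^2$ everywhere.

Fix a small coordinate ball $O$ about $x_0$, independent of $R$, such that $\Gamma$ and $\Gamma^{-1}$ are single-valued and smooth near $\cl O$ and $G(\cl O)$. Put $K=\cl B_{4R}\subset O$. The map $G_\ell$ defined on $O$ by $u_\ell$ has positive Jacobian and equals $G$ outside $K$. By degree theory it is a diffeomorphism of $O$ onto $G(O)$, with $G_\ell(K)=G(K)$. Extend it by $G$ outside $O$. It pulls $f^-$ back to a density $f_\ell\in\FF$ equal to $f^+$ outside $B_{4R}$.

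To see that $G_\ell$ is optimal, fix $y\in\cl V$ and consider the minimizers of $u_\ell-b(\cdot,y)$ on $\cl U$. By (P1), a minimizer in $O$ must equal $G_\ell^{-1}(y)$. If $y\notin G(K)$, neither this function nor $u-b(\cdot,y)$ has a minimizer in $K$. The two then have the same minimum and the same minimizers. If $y\in G(K)$ and $R$ is small, all minimizers lie in $O$, because $x_0$ is the only minimizer of $u-b(\cdot,y_0)$.

So if we set $v_\ell(y)=\max_x\{b(x,y)-u_\ell(x)\}$, then $v_\ell=v$ outside $G(K)$. The zero set of $\Delta_\ell=u_\ell+v_\ell-b$ is the graph of $G_\ell$ over $O$ and coincides with $\Gamma$ elsewhere. Thus $G_\ell$ is optimal, with potentials $u_\ell,v_\ell$.

\emph{Step 4: the blow-up.}
Now fix $R$. Since $N_R=0$ near the origin, we have $\ell^{-4}Z(\ell s,\ell t,\ell^2z)\to Z^0$ in $C^\infty_{loc}$. So after blow-up $u_\ell\to u^0$ in $C^\infty_{loc}$, and $G_\ell\to G^0$ in $C^\infty_{loc}$ by the implicit function theorem. Since $G^0$ is a diffeomorphism of $\R^n$, the inverse maps converge too, and hence $v_\ell\to v^0$. The blow-up leaves $\det\mathcal H$ unchanged, and this determinant equals $1$ for the model. So $f_\ell\to f^+(x_0)$, and (a) is proved.

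For (b), choose $M'\ge M$ so large that $|G^0(x)|<M'$ and $\Delta^0(x,y)>M+1$ whenever $|x|\le M$ and $|y|=M'$. Suppose $|x|\le M$ and $\Delta_\ell(x,y)\le M$ for some $|y|>M'$. For small $\ell$, the minimum of $\Delta_\ell(x,\cdot)$ over $\{y\in\cl V:|y|\ge M'\}$ is then attained at a point $y^*$ with $|y^*|>M'$.

If $y^*\in G(O)$, then $v_\ell$ is smooth at $y^*$, and (P1) gives $y^*=G_\ell(x)$. This contradicts (a). If $y^*\notin G(O)$, return to the original scale. There $x\to x_0$, $u_\ell(x)\to0$ and $v_\ell(y^*)=v(y^*)$. So the gap at $(x,y^*)$ is at least $\min_{\cl V\setminus G(O)}\Delta(x_0,\cdot)-o(1)$. This minimum is positive, so the gap exceeds $M\ell^4$, again a contradiction. The case $|y|\le M$ is symmetric.
\end{proof}

\section{Tears in arbitrarily small balls}\label{S:tear}

It remains to transfer the tear of Proposition~\ref{P:torn} to the true cost. We prescribe only the new density, and use duality to locate its optimal plan.

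\begin{theorem}[Local creation of a tear]\label{T:tear}
Assume {\bf (H)}. For every small $R>0$ there is a density in $\FF$, equal to $f^+$ outside $B_{4R}$, whose optimal map is torn in $B_{4R}$.
\end{theorem}

\begin{proof}
Take $f_\ell$ from Proposition~\ref{P:cascade} and work in the blow-up at scale $\ell$. Multiply all measures by $\ell^{-2n}$. The source measure $\mu_\ell$ then has a Lebesgue density converging locally uniformly to a positive constant.

Take $u^1,v^1,G^1$ from Proposition~\ref{P:torn}, with $\eta$ so small that $(1\pm2\eta)f^+(x_0)\in(\lambda,\Lambda)$. The map $\Theta=(G^1)^{-1}\circ G^0$ is a diffeomorphism between open sets of full measure, and it is the identity outside a compact set. For small $\ell$, the measure $\Theta_\#\mu_\ell$ therefore corresponds to a density $f'_\ell\in\FF$ equal to $f^+$ outside the original ball $B_{4R}$. Let $\pi_\ell$ be its optimal plan onto $f^-$, and let $\Gamma'_\ell$ be the corresponding $c$-subdifferential.

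\emph{Step 1: the new plan has small gap.}
Put
\[
\Phi_\ell(x,y):=\Delta_\ell(x,y)+(u^1-u^0)(x)+(v^1-v^0)(y).
\]
Choose $M$ larger than $\sup|u^1-u^0|+\sup|v^1-v^0|$, and so large that $u^1-u^0$, $v^1-v^0$ and $\Theta-\mathrm{id}$ vanish outside $B_M$. Let $M'$ be given by Proposition~\ref{P:cascade}(b). Then $\Phi_\ell\ge0$ outside $\cl B_{M'}\times\cl B_{M'}$, while $\Phi_\ell\to\Delta^1\ge0$ locally uniformly.

The function $\Phi_\ell$ differs from the rescaled cost by a function of $x$ plus a function of $y$. The plan $(\Theta,G_\ell)_\#\mu_\ell$ has the same marginals as $\pi_\ell$. So optimality gives
\[
\int\Phi_\ell\,d\pi_\ell\le\int\Phi_\ell(\Theta(x),G_\ell(x))\,d\mu_\ell(x).
\]
The integrand on the right vanishes for $|x|>M'$. On $\cl B_{M'}$ it converges uniformly to $\Delta^1(\Theta(x),G^0(x))=0$. Hence
\begin{equation}\label{gapzero}
\int|\Phi_\ell|\,d\pi_\ell\to0 .
\end{equation}

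\emph{Step 2: every point of the graph of $G^1$ is approximated.}
Let $x$ lie in the domain of $G^1$, and let $D'$ be a small closed ball about $x$. The mass of $\pi_\ell$ over $D'$ is bounded below. By \eqref{gapzero}, there are $x_\ell\in D'$ with $\Gamma'_\ell[x_\ell]=\{y_\ell\}$ and $\Phi_\ell(x_\ell,y_\ell)\to0$. By Proposition~\ref{P:cascade}(b) the $y_\ell$ are bounded, so all limit points of $(x_\ell,y_\ell)$ lie in $\Gamma^1$. Letting $D'$ shrink slowly with $\ell$, we obtain such pairs converging to $(x,G^1(x))$.

\emph{Step 3: all finite limit points lie in $\Gamma^1$.}
Let $(\hat x,\hat y)$ be a limit of points of $\Gamma'_\ell$ along a sequence $\ell\to0$. Each $\Gamma'_\ell$ is cyclically monotone for the rescaled cost. By Step 2, the union of the graph of $G^1$ with $(\hat x,\hat y)$ is cyclically monotone for $-b^0$. By the Rockafellar--R\"uschendorf theorem \cite{Ru}, there is a real function $\hat u$ on the first projection of this set such that $x$ minimizes $\hat u-b^0(\cdot,y)$ for each pair $(x,y)$ in the set.

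Since $G^1$ is bounded on bounded sets, $\hat u$ extends to a locally Lipschitz function on $\R^n$. Its gradient is $D_xb^0(x,G^1(x))=Du^1(x)$ almost everywhere. So $\hat u-u^1$ is constant, and $\hat x$ minimizes $\Delta^1(\cdot,\hat y)$. The minimum is zero by Proposition~\ref{P:torn}(b). Thus $(\hat x,\hat y)\in\Gamma^1$.

\emph{Step 4: the tear.}
Let $V_1$ be the open unit ball about $e_2$ in the blown-up variables, and let $V_2$ be the complement of its closure, including all points outside the chart. By Proposition~\ref{P:torn}(c), there is a closed ball $D$ about the origin such that $\Gamma^1[D]$ misses $\p V_1$. By Step 3, $\Gamma'_\ell[D]$ also misses $\p V_1$ when $\ell$ is small, so it is covered by $V_1$ and $V_2$. By Proposition~\ref{P:torn}(c) and Step 2, there are interior points $x_1,x_2$ of $D$ with $\Gamma'_\ell[x_i]\subset V_i$. So the optimal map of $f'_\ell$ is torn in the sense of Definition~\ref{D:torn}.
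\end{proof}

\end{document}
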